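\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\fk}[1]{{\mathfrak{#1}}}
\newcommand{\id}{{\mathbf 1}}
\newcommand{\e}{{\varepsilon}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}

\title[Torsion in K-theory for $\widetilde A_n$ groups]{Boundary distributions and torsion in K-theory for $\widetilde A_n$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a torsion free uniform lattice on an $\widetilde A_n$ building, with boundary $C^*$-algebra $\fk A_\Gamma$. The $n$th power of the order of $[\id]$ in $K_0(\fk A_\Gamma)$ is shown to divide $\chi(\Gamma)$. For torsion free $\widetilde A_2$ groups of order $q$, the Robertson--Steger conjecture on the order of $[\id]$ is proved whenever $q+1$ is not divisible by $8$, by $27$ or by the square of a prime $\ell\ge5$. For lattices defined by hermitian forms, theta series produce a large amount of further torsion. It follows that, in every dimension $n\ge2$, infinitely many commensurability classes of lattices in $\SU(n,1)$ defined by division algebras have infinite congruence kernel.
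\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a locally finite thick building of type $\widetilde A_n$ and order $q$, where $n\ge2$. A \emph{lattice on $\Delta$} will mean a torsion free group $\Gamma$ of type rotating automorphisms which acts freely on the vertices, with finitely many orbits. If there is one orbit, $\Gamma$ is a torsion free $\widetilde A_n$ group. The action on the Furstenberg boundary $\Omega$ gives a crossed product $\fk A_\Gamma=C(\Omega)\rtimes\Gamma$.

For $\widetilde A_2$ groups these algebras are classified by their $K$-groups and the class $[\id]$ of the identity \cite{rs2}. Both $K$-groups have the form $\bb Z^{2b}\oplus T$ with $T$ finite \cite{rs3}, and Robertson \cite{ro12} identified $b$ with the second Betti number in the torsion free case. What remains of the invariant is the group $T$ and the element $[\id]\in T$. They are the subject of this article.

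The class $[\id]$ has finite order for every $n$, and the bounds in \cite{ro01,ro05} grow linearly with the covolume of $\Gamma$. For an $\widetilde A_2$ group, Robertson and Steger \cite[Section 8]{rs3} showed that the order divides $q^2-1$ and is a multiple of
\[
m_0=\frac{q-1}{\gcd(q-1,3)} .
\]
Their computations led to the conjecture that the order is exactly $m_0$. King and Robertson \cite{kr} proved this when $q\not\equiv1\pmod 3$ and the presentation of $\Gamma$ is invariant under a Singer group. The first two results below require no symmetry, and they apply to exotic buildings.

\begin{theorem}\label{power}
If $\Gamma$ is a lattice on an $\widetilde A_n$ building and $m$ is the order of $[\id]$ in $K_0(\fk A_\Gamma)$, then $m^n$ divides $\chi(\Gamma)$.
\end{theorem}

\begin{theorem}\label{unit}
If $\Gamma$ is a torsion free $\widetilde A_2$ group of order $q$, then the order of $[\id]$ in $K_0(\fk A_\Gamma)$ is $tm_0$, where $t^2$ divides $q+1$. The conjectured equality $t=1$ holds in each of the following cases.
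\begin{itemize}
\item[(i)] $q+1$ is not divisible by $8$, by $27$ or by the square of a prime $\ell\ge5$.
\item[(ii)] The triangle presentation of $\Gamma$ is invariant under a Singer group.
\end{itemize}
\end{theorem}

Both theorems concern the group of coinvariants $A(\Gamma)=C(\cl P,\bb Z)_\Gamma$ of the minimal boundary $\cl P$, which maps to $K_0(\fk A_\Gamma)$. Although its element $[\id]$ has small order, the group $A(\Gamma)$ can be very large.

Let $E$ be a totally imaginary quadratic extension of a totally real number field $F$. Let $V$ be a totally definite hermitian space of dimension $n+1$ over $E$, let $\fk p$ be a finite place of $F$ which splits in $E$, and put $\bb K=F_{\fk p}$. The two places above $\fk p$ give two identifications of $\mathrm U(V)(\bb K)$ with $\GL_{n+1}(\bb K)$, and either may be used. A torsion free lattice in $\PGL_{n+1}(\bb K)$ is \emph{of hermitian type} if it is commensurable with the image of a $\{\fk p\}$-arithmetic subgroup of $\SU(V)$. Mumford's group \cite{mu} is an example. If $r$ is a prime, an \emph{$r$-tower} in a group is a sequence of subgroups $(\Gamma_k)_{k\ge0}$ of finite index, such that each $\Gamma_k$ is normal in $\Gamma_0$ and $\Gamma_0/\Gamma_k$ is an $r$-group.

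\begin{theorem}\label{large}
Let $\Gamma$ be of hermitian type. There is a prime $r$ such that, for infinitely many primes $\ell$, the group $\Gamma$ contains an $r$-tower with
\[
\dim_{\bb F_\ell}A(\Gamma_k)\otimes\bb F_\ell\longrightarrow\infty .
\]
If $n=2$, the $\ell$-rank of the torsion subgroup of $K_0(\fk A_{\Gamma_k})$ also tends to infinity.
\end{theorem}

This torsion has a consequence outside K-theory. Serre \cite{se} conjectured that arithmetic lattices of rank one have infinite congruence kernel. For lattices in $\SU(n,1)$ defined by hermitian forms over $E$, this follows from Kazhdan's construction \cite{kaz} of congruence subgroups with positive first Betti number. That method is unavailable for the lattices in the next theorem, because all their congruence subgroups have first Betti number zero \cite{rog,cl93}.

\begin{theorem}\label{csp}
Let $D$ be a central division algebra of degree $n+1$ over $E$, with an involution of the second kind. Suppose that the $F$-group $\SU(D)$ is $\SU(n,1)$ at one real place and compact at the others. Suppose also that $D$ ramifies only at the two places above a single place $\fk p$ of $F$, with invariants $\pm\frac1{n+1}$. Then the congruence kernel of $\SU(D)$ is infinite.
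\end{theorem}

Such algebras exist for every $n$, every $E/F$ and every split place $\fk p$ \cite[Section 2]{cl91}. The theorem therefore applies to infinitely many commensurability classes in each dimension.

There are two main ideas. The first is that $n+1$ distributions on $\cl P$ define a harmonic cochain by means of a determinant, and that $\chi(\Gamma)$ is a sum of such determinants. The second is that theta series give $\Gamma$-invariant homogeneous distributions on $\bb K^{n+1}$, which descend to $\cl P$ after reduction modulo a suitable prime.

\begin{remark}
For a free group acting on the boundary of a tree the order of $[\id]$ is $|\chi(\Gamma)|$. Emerson and Meyer \cite{em} extended this to visual boundaries. Theorem \ref{power} shows that the Furstenberg boundary behaves quite differently in higher rank.
\end{remark}

\begin{remark}
The Robertson--Steger conjecture is not proved here in full. The prime powers $q<50$ excluded by Theorem \ref{unit}(i) are $7,23,31,47$ and $49$. Groups with torsion are not covered; see Remark \ref{torsion}. Theorem \ref{csp} makes no assertion about algebras with other ramification.
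\end{remark}

\begin{remark}
The determinants in Section \ref{identity} are modelled on the harmonic cochains attached to logarithmic forms on Drinfeld's space \cite{ss,ds}. Lemma \ref{quadratic} was suggested by the Riemann--Roch formula on Mumford's surfaces. The use of the oscillator representation goes back to \cite{kaz}. Related links between automorphic congruences and torsion in cohomology appear in \cite{bo,cv}.
\end{remark}

\section{Boundary distributions}\label{boundary}

Put $d=n+1$ and $N_j=1+q+\dots+q^{j-1}$. Vertices of $\Delta$ have types in $\bb Z/d\bb Z$. An edge $(u,v)$ is called \emph{directed} if the type of $v$ exceeds that of $u$ by one. The vertices of a chamber are written $c=(v_0,\dots,v_n)$, with indices modulo $d$, so that each $(v_j,v_{j+1})$ is directed. This labelling is unique up to cyclic permutation.

The minimal boundary $\cl P$ is the set of parallelism classes of rays made of directed edges. Let $\cl P(u,v)$ be the set of classes whose representative ray from $u$ starts with the directed edge $(u,v)$. These sets are nonempty, compact and open, and their characteristic functions span $C(\cl P,\bb Z)$. Write $\cl P_j(c)=\cl P(v_j,v_{j+1})$.

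\begin{lemma}\label{partition}
Let $c=(v_0,\dots,v_n)$ be a chamber.
\begin{itemize}
\item[(a)] The $N_d$ sets $\cl P(v_0,v)$ partition $\cl P$.
\item[(b)] The sets $\cl P_0(c),\dots,\cl P_n(c)$ partition $\cl P$. For $0\le j\le n$, the set $\cl P_j(c)$ is a union of $q^j$ of the sets in \textup{(a)}.
\item[(c)] As $c'$ runs over the $q+1$ chambers containing the panel of $c$ opposite $v_j$, the sets $\cl P_{j-1}(c')$ partition $\cl P_{j-1}(c)\cup\cl P_j(c)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=2$, (a) and the first part of (b) are proved in \cite[Section 4]{kr}. It is also shown there that $\cl P(v_2,v_0)$ is a union of $q^2$ sets $\cl P(v_0,v)$, which gives the rest of (b).

For $n\ge3$, $\Delta$ is the building of $\bb K^d$ for a possibly skew local field $\bb K$, with uniformizer $\varpi$ \cite{ti}. A chamber is a chain of lattices $L_0\subset L_1\subset\dots\subset L_d=\varpi^{-1}L_0$. The space $\cl P$ consists of the lines in $\bb K^d$, and $\cl P_j(c)$ consists of those which meet $L_{j+1}\setminus L_j$. Each line reduces to a point of the projective space of $L_d/L_0$, and the sets in (a) are the fibres of this reduction. A line belongs to $\cl P_j(c)$ exactly when its reduction lies in $L_{j+1}/L_0$ but not in $L_j/L_0$. This proves (a) and (b).

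For (c), note that $\cl P_{j-1}(c')\cup\cl P_j(c')$ is independent of $c'$, being the complement of the other sets $\cl P_i(c)$. By (b), applied with initial vertex $v_{j-1}$, it is a union of $q+1$ sets $\cl P(v_{j-1},v)$. These must be the $q+1$ sets $\cl P_{j-1}(c')$.
\end{proof}

A \emph{distribution} with values in an abelian group $B$ is a homomorphism $\mu:C(\cl P,\bb Z)\to B$. Its \emph{mass} is $\mu(\id)$. The $\Gamma$-invariant distributions form the group $\Hom(A(\Gamma),B)$. The group $A(\Gamma)$ is finitely generated, since there are finitely many orbits of edges. The natural projection $\Omega\to\cl P$ induces a homomorphism
\begin{equation}\label{toK}
A(\Gamma)\longrightarrow K_0(\fk A_\Gamma),\qquad [\id]\longmapsto[\id].
\end{equation}

A lattice $\Gamma$ acts freely on the simplices of $\Delta$, because it is torsion free. If it has $\nu$ orbits of vertices, then it has $\nu N_1N_2\cdots N_d/d$ orbits of chambers, and
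\begin{equation}\label{euler}
\chi(\Gamma)=\frac{\nu}{d}\prod_{i=1}^n(1-q^i)
\end{equation}
by the count of simplices in \cite[Section 4]{ro01}.

\section{Harmonic cochains and the class of the identity}\label{identity}

Given rational valued distributions $\mu_0,\dots,\mu_n$ and a labelled chamber $c$, define
\[
\langle\mu_0,\dots,\mu_n\rangle_c=\det\bigl(\mu_i(\cl P_j(c))\bigr)_{0\le i,j\le n}.
\]

\begin{lemma}\label{harmonic}
\textup{(a)} The sum of $\langle\mu_0,\dots,\mu_n\rangle_c$ over the chambers containing a given panel is zero, provided that they are labelled so as to agree on the panel.

\textup{(b)} If $\mu_0,\dots,\mu_{n+1}$ have mass one, then
\[
\sum_{i=0}^{n+1}(-1)^i\langle\mu_0,\dots,\widehat{\mu_i},\dots,\mu_{n+1}\rangle_c=0 .
\]
\end{lemma}

\begin{proof}
(a) Suppose that the panel is opposite $v_j$. Only columns $j-1$ and $j$ depend on $c$. Add the first of these to the second. Column $j$ now has entries $\mu_i(U)$, where $U=\cl P_{j-1}(c)\cup\cl P_j(c)$ is independent of $c$. By Lemma \ref{partition}(c), summing over $c$ replaces column $j-1$ by this same column. The result is therefore zero.

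(b) Adjoin a column of ones to the matrix $(\mu_i(\cl P_j(c)))$, which has $n+2$ rows. By Lemma \ref{partition}(b) the new column is the sum of the others, so the determinant vanishes. Expand it along the new column.
\end{proof}

\begin{proposition}\label{gaussbonnet}
Assign to each vertex $v$ a rational valued distribution $\mu_v$ of mass one, in such a way that $\mu_{\gamma v}=\gamma\mu_v$ for $\gamma\in\Gamma$. Then
\begin{equation}\label{GB}
\sum_{c}\langle\mu_{v_0},\dots,\mu_{v_n}\rangle_c=\chi(\Gamma),
\end{equation}
where $c=(v_0,\dots,v_n)$ runs over representatives for the $\Gamma$-orbits of chambers.
\end{proposition}

\begin{proof}
A cyclic relabelling of $c$ permutes the rows and the columns in the same way, so each term is well defined. Passing to a subgroup of finite index multiplies both sides by the index. Thus $\Gamma$ may be assumed to preserve types, and every chamber may be labelled so that $v_i$ has type $i$.

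The first step is to show that the left side of (\ref{GB}) is independent of the family $(\mu_v)$. It is enough to consider a second family $(\mu'_v)$ which differs from the first only at vertices of one type $k$. Apply Lemma \ref{harmonic}(b) to
\[
\mu_{v_0},\dots,\mu_{v_k},\mu'_{v_k},\dots,\mu_{v_n}.
\]
This expresses the change in the term for $c$ as a signed sum, over $i\ne k$, of the determinants in which $\mu_{v_i}$ is omitted. The distributions in the $i$th determinant depend only on the panel opposite $v_i$, and its sign does not depend on $c$. Group the chambers according to this panel. Since $\Gamma$ acts freely on panels, Lemma \ref{harmonic}(a) shows that the total change is zero.

It remains to evaluate the sum for one family. For each $u$ in a set of representatives for the vertex orbits, choose a point in every set $\cl P(u,v)$ and give it mass $1/N_d$. Extend this choice equivariantly. By Lemma \ref{partition}(b), the matrix $(\mu_{v_i}(\cl P_j(c)))$ is then the circulant with first row $N_d^{-1}(1,q,\dots,q^n)$. Its determinant is
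\[
N_d^{-d}\prod_{\zeta^d=1}\frac{1-q^d}{1-q\zeta}=\frac{(1-q^d)^n}{N_d^{d}}=\frac{(1-q)^n}{N_d}.
\]
Multiplying by the number of orbits of chambers gives (\ref{euler}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Let $m$ be the order of $[\id]$ in $A(\Gamma)$ if that order is finite, and any positive integer otherwise. Since $\bb Q/\bb Z$ is injective, there is an invariant $\bb Q/\bb Z$-valued distribution of mass $1/m$. The abelian group $C(\cl P,\bb Z)$ is free, so this distribution lifts to a rational valued distribution $\rho$. After adding an integer multiple of a point mass, $\rho(\id)=1/m$. For each $\gamma\in\Gamma$, the distribution $\gamma\rho-\rho$ is integer valued.

Put $\mu_{\gamma u}=m\,\gamma\rho$, where $u$ runs over representatives for the vertex orbits. These distributions have mass one, and the difference of any two takes values in $m\bb Z$. In the determinant $\langle\mu_{v_0},\dots,\mu_{v_n}\rangle_c$, replace the first column by the sum of all the columns, which is a column of ones. Then subtract the first row from the others. What remains is an $n\times n$ determinant with entries in $m\bb Z$. Proposition \ref{gaussbonnet} now shows that $m^n$ divides $\chi(\Gamma)$.

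Since $\chi(\Gamma)\ne0$, it follows that $[\id]$ has finite order in $A(\Gamma)$. By (\ref{toK}), its order in $K_0(\fk A_\Gamma)$ divides $m$.
\end{proof}

Now let $\Gamma$ be a torsion free $\widetilde A_2$ group. By \cite{cmsz}, its generators are the points of a projective plane $P$ of order $q$, equipped with a bijection $\lambda$ from points to lines. Its relations are $xyz=1$ for $(x,y,z)$ in a triangle presentation $\cl T$. The set $\cl T$ is stable under cyclic permutation. A pair $(x,y)$ extends to a triple in $\cl T$ if and only if $y\in\lambda(x)$, and the extension is unique. There is no triple $(x,x,x)$, so all cyclic orbits in $\cl T$ have three elements. Let $\cl T'$ be the set of these orbits. With $N=q^2+q+1$,
\[
\chi(\Gamma)=1+\tfrac13N(q-2)=\tfrac13(q-1)^2(q+1).
\]

Following \cite{kr}, let $A_{\cl T}$ be the abelian group generated by $P$ and an element $\e$, subject to
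\begin{equation}\label{AT}
\sum_{x\in P}x=\e,\qquad x+\sum_{y\in\lambda(x)}y=\e\quad(x\in P),\qquad x+y+z=\e\quad((x,y,z)\in\cl T).
\end{equation}
Lemma \ref{partition} gives a homomorphism $A_{\cl T}\to A(\Gamma)$ which sends $x$ to the class of $\cl P(1,x)$ and $\e$ to $[\id]$. Summing the middle relation over $x$ gives $(q^2-1)\e=0$. The next lemma gains a factor of $2$ over Theorem \ref{power}.

\begin{lemma}\label{quadratic}
Let $m$ be the order of $\e$ in $A_{\cl T}$. Then $m^2$ divides $\chi(\Gamma)$. If $m$ is even, then $2m^2$ divides $\chi(\Gamma)$.
\end{lemma}

\begin{proof}
Put $e=1/m$. Choose a homomorphism $A_{\cl T}\to\bb Q/\bb Z$ sending $\e$ to $e$, and lift its values on $P$ to a function $f:P\to\bb Q$ with $\sum_xf(x)=e$. The numbers
\[
h(x)=f(x)+\sum_{y\in\lambda(x)}f(y)-e,\qquad k(x,y,z)=f(x)+f(y)+f(z)-e
\]
are integers, for $x\in P$ and $(x,y,z)\in\cl T$. Their sums are
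\[
\sum_{\cl T'}k=(q+1)e-\tfrac13(q+1)Ne,\qquad \sum_Ph=(q+2)e-Ne .
\]
Let $a=\sum_xf(x)^2$ and $b=\sum_x\sum_{y\in\lambda(x)}f(x)f(y)$. Each point lies on $q+1$ lines and two distinct points lie on exactly one, so
\[
\sum_x\Bigl(\sum_{y\in\lambda(x)}f(y)\Bigr)^2=qa+e^2 .
\]
Using this and the cyclic symmetry of $\cl T$,
\begin{align*}
\sum_{\cl T'}k^2&=(q+1)a+2b-2(q+1)e^2+\tfrac13(q+1)Ne^2,\\
\sum_Ph^2&=(q+1)a+2b+e^2-2(q+2)e^2+Ne^2 .
\end{align*}
Consequently
\[
\sum_{\cl T'}k^2-\sum_Ph^2=\chi(\Gamma)e^2,\qquad \sum_{\cl T'}k-\sum_Ph=-\chi(\Gamma)e .
\]
The first identity shows that $\chi(\Gamma)/m^2$ is an integer. The two left sides are congruent modulo $2$, so $(m+1)\chi(\Gamma)/m^2$ is even. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unit}]
The order of $[\id]$ is a multiple $tm_0$ of $m_0$, by \cite[Section 8]{rs3}, and it divides the order of $\e$. Since $\chi(\Gamma)$ is an integer, $3$ does not divide $q$. By Lemma \ref{quadratic}, $t^2$ divides
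\[
\frac{\chi(\Gamma)}{m_0^2}=\begin{cases}3(q+1)&\text{if }q\equiv1\pmod3,\\ (q+1)/3&\text{if }q\equiv2\pmod3,\end{cases}
\]
and so does $2t^2$ if $t$ is even. In the first case $3(q+1)$ is not divisible by $9$, so $t$ is prime to $3$. Thus $t^2$ divides $q+1$ in both cases. If $3$ divides $t$ then $27$ divides $q+1$, and if $2$ divides $t$ then $8$ divides $q+1$. This proves (i).

In case (ii), King and Robertson \cite[Section 3.1]{kr} show that $(q-1)\e=0$. Hence $t$ divides $\gcd(q-1,3)$. It has just been seen that $t$ is prime to $3$ when $q\equiv1\pmod3$, so $t=1$.
\end{proof}

\begin{remark}\label{torsion}
It is conjectured in \cite[Section 3.1]{kr} that $\e$ has order $m_0$ in $A_{\cl T}$ for every Singer invariant presentation. The lower bound is proved there, so the argument above confirms this in the torsion free case. It can fail when there is torsion. Let $q=4$, $P=\bb Z/21\bb Z$, $\lambda(x)=x+\{0,10,13,14,19\}$ and
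\[
\cl T=\{(x,x+\xi,x+5\xi): x\in P,\ \xi\in\lambda(0)\}.
\]
The assignment $x\mapsto\frac19+\frac x3$, $\e\mapsto\frac13$ satisfies (\ref{AT}) in $\bb Q/\bb Z$, although $m_0=1$. This example concerns $A_{\cl T}$ only, and does not determine the order of $[\id]$ in $K_0$.
\end{remark}

\section{Theta distributions}\label{theta}

Let $E$, $F$, $V$, $\fk p$ and $\bb K$ be as in the introduction. Let $\cl O$ be the valuation ring of $\bb K$, with uniformizer $\varpi$. Write $\mathbf U=\mathrm U(V)$ and $\mathbf G=\SU(V)$. Let $\bb A$ be the adele ring of $F$, and let $\bb A'$ be the ring of finite adeles away from $\fk p$. For a compact open subgroup $J$ of $\mathbf G(\bb A')$, the group $\Gamma(J)=\mathbf G(F)\cap J$ is a cocompact lattice in $\SL_d(\bb K)$.

Let $S$ be the group of locally constant, compactly supported, $\cl O^\times$-invariant functions $\bb K^d\setminus\{0\}\to\bb Z$. It is a module over $R=\bb Z[\tau,\tau^{-1}]$, where $(\tau f)(x)=f(\varpi^{-1}x)$. Summation over the orbits of $\varpi^{\bb Z}$ gives an equivariant isomorphism
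\begin{equation}\label{descend}
S/(\tau-1)S\cong C(\cl P,\bb Z).
\end{equation}
For $\beta\in\bb C^\times$, let $\cl E_\beta$ be the space of additive maps $\mu:S\to\bb C$ with $\mu\circ\tau=\beta\mu$. Let $I_\beta$ be the kernel of the ring homomorphism $R\to\bb C$ which sends $\tau$ to $\beta$.

\begin{lemma}\label{reduction}
Let $\Gamma$ be a cocompact lattice in $\SL_d(\bb K)$ and let $\ell$ be a prime. If $I_\beta$ is contained in the ideal $(\ell,\tau-1)$, then
\[
\dim_{\bb F_\ell}A(\Gamma)\otimes\bb F_\ell\ \ge\ \dim_{\bb C}\cl E_\beta^\Gamma .
\]
\end{lemma}

\begin{proof}
The group $S$ is spanned by the characteristic functions of sets $\cl O^\times x+M$, where $M$ is a lattice in $\bb K^d$ and $x\notin M$. Such a set equals $L\setminus L'$, where $L=\cl Ox+M$ and $L'=\cl O\varpi x+M$. Up to homothety, the pair $L'\subset L$ is a directed edge of the building. There are finitely many $\Gamma$-orbits of edges, so $S_\Gamma$ is a finitely generated $R$-module.

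By (\ref{descend}), its fibre at the maximal ideal $(\ell,\tau-1)$ is $A(\Gamma)\otimes\bb F_\ell$. Its fibre at the prime ideal $I_\beta$, with scalars extended to $\bb C$, has dual $\cl E_\beta^\Gamma$. By Nakayama's lemma, the dimension of the fibre cannot decrease under specialization.
\end{proof}

Elements of $\cl E_\beta$ will be obtained from the oscillator representation. Regard $V$ as a symplectic space of dimension $2d$ over $F$, using the imaginary part of the hermitian form, and let $\mathbf H$ be its Heisenberg group. The following facts are standard; see \cite{we}, \cite[Section 3.1]{gr} and \cite{ku}. The group $\mathbf H(\bb A)\rtimes\mathbf U(\bb A)$ acts on the Schwartz--Bruhat space of $\bb A^d$ by a representation
\[
\omega=\omega_\infty\otimes\omega_{\fk p}\otimes\omega' ,
\]
and the functional $\theta(\phi)=\sum_{\xi\in F^d}\phi(\xi)$ is invariant under $\mathbf H(F)\rtimes\mathbf U(F)$. The three factors have the following properties.
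\begin{itemize}
\item[(W1)] The compact group $\mathbf U(F\otimes\bb R)$ acts on a Gaussian $\phi_\infty\in\omega_\infty$ by a unitary character. In particular, $\mathbf G(F\otimes\bb R)$ fixes $\phi_\infty$.
\item[(W2)] The representation $\omega'$ of $\mathbf U(\bb A')$ is smooth.
\item[(W3)] The space $\omega_{\fk p}$ may be identified with $C_c^\infty(\bb K^d)$ so that
\[
(\omega_{\fk p}(g)f)(x)=\kappa(\det g)\,|\det g|^{-1/2}f(g^{-1}x),\qquad g\in\GL_d(\bb K),
\]
where $\kappa$ is a unitary character of $\bb K^\times$.
\end{itemize}
Property (W3) holds for both identifications of $\mathbf U(\bb K)$ with $\GL_d(\bb K)$, since both summands of $V\otimes_F\bb K$ are Lagrangian. For $\phi'\in\omega'$ and $f\in S\otimes\bb C$, define
\[
\mu_{\phi'}(f)=\theta(\phi_\infty\otimes f\otimes\phi').
\]
If $J$ fixes $\phi'$, then $\mu_{\phi'}$ is invariant under $\Gamma(J)$.

\begin{lemma}\label{separate}
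If $f\ne0$, then $\mu_{\phi'}(f)\ne0$ for some $\phi'\in\omega'$.
\end{lemma}

\begin{proof}
Choose $\phi'_0\ne0$ and put $\phi=\phi_\infty\otimes f\otimes\phi_0'$. The function $g\mapsto\theta(\omega(g)\phi)$ on $\mathbf H(\bb A)$ is continuous and left invariant under $\mathbf H(F)$. It is not identically zero, because the values of $\phi$ occur among its Fourier coefficients along a Lagrangian subgroup. By weak approximation, $\mathbf H(F)\mathbf H(\bb A')$ is dense in $\mathbf H(\bb A)$. The function is therefore nonzero at some $g\in\mathbf H(\bb A')$. Take $\phi'=\omega'(g)\phi'_0$.
\end{proof}

\begin{proposition}\label{eigen}
For infinitely many primes $\ell$ there exist $\beta\in\bb C^\times$ and a compact open subgroup $J$ such that
\[
|\beta|=q^{-d/2},\qquad \cl E_\beta^{\Gamma(J)}\ne0,\qquad I_\beta\subset(\ell,\tau-1).
\]
\end{proposition}

\begin{proof}
Let $\pi\in E$ generate a positive power of a prime above $\fk p$, and put $a=\pi/\overline\pi$. The scalar $a$ belongs to $\mathbf U(F)$. Replacing it by its inverse if necessary, its image in $\GL_d(\bb K)$ is a scalar of valuation $h>0$. It is a unit away from $\fk p$, so it lies in a compact subgroup of $\mathbf U(\bb A')$. By (W2), $\omega'$ is spanned by eigenvectors for $a$, and the eigenvalues are roots of unity.

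Suppose that $\omega'(a)\phi'=\zeta\phi'$. The invariance of $\theta$ under $a$, together with (W1) and (W3), gives
\[
\mu_{\phi'}\circ\tau^h=c\,\zeta^{-1}\mu_{\phi'},
\]
where $c$ is independent of $\phi'$ and $|c|=q^{-hd/2}$. Hence $\mu_{\phi'}$ is a sum of elements of the spaces $\cl E_\beta$ with $\beta^h=c\zeta^{-1}$. Each summand is obtained from $\mu_{\phi'}$ by applying a polynomial in $\tau$, so it is invariant under some $\Gamma(J)$.

Let $\cl B$ be the set of $\beta$ for which a nonzero summand occurs, as the eigenvector $\phi'$ varies. Suppose that $\cl B$ is finite, and choose $0\ne f_0\in S$. The function $\prod_{\beta\in\cl B}(\tau-\beta)f_0$ is nonzero, since $f_0$ has compact support in $\bb K^d\setminus\{0\}$. It is annihilated by every $\mu_{\phi'}$, contrary to Lemma \ref{separate}. Thus $\cl B$ is infinite. All its elements are products of a fixed number $\beta_0$, of modulus $q^{-d/2}$, with roots of unity.

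If $\beta_0$ is transcendental, then $I_\beta=0$ for $\beta\in\cl B$ and there is nothing more to prove. Suppose that $\beta_0$ is algebraic. Let $\Sigma$ be any finite set of primes such that $\beta_0$ is a unit outside $\Sigma$. Since $\beta_0$ is not a root of unity, a theorem of Baker, Ih and Rumely \cite[Theorem 0.1]{bir} applies. It states that, for all but finitely many roots of unity $\zeta$, the congruence $\beta_0\zeta\equiv1$ holds at some place of $\overline{\bb Q}$ above a prime $\ell\notin\Sigma$. Some $\beta\in\cl B$ therefore satisfies such a congruence, and then $I_\beta\subset(\ell,\tau-1)$. As $\Sigma$ can be enlarged at will, infinitely many primes $\ell$ arise.
\end{proof}

Fix a second finite place $\fk r\ne\fk p$ of $F$ which splits in $E$, and let $r$ be its residue characteristic. Take $\beta$ and $J$ as in Proposition \ref{eigen}. After shrinking, $J=J_0\times J^{\fk r}$, where $J_0$ is a pro-$r$ subgroup of $\mathbf G(F_{\fk r})$ and $J^{\fk r}$ is the factor away from $\fk r$. Choose a decreasing sequence of open normal subgroups $J_k$ of $J_0$ with trivial intersection. The groups $\Gamma'_k=\Gamma(J_k\times J^{\fk r})$ form an $r$-tower.

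\begin{lemma}\label{growth}
The dimension of $\cl E_\beta^{\Gamma'_k}$ tends to infinity with $k$.
\end{lemma}

\begin{proof}
Let $\Gamma^*$ be the group of elements of $\mathbf G(F)$ whose component away from $\fk p$ and $\fk r$ lies in $J^{\fk r}$. Since $\mathbf G(F_{\fk r})$ is not compact, strong approximation \cite[Theorem 7.12]{pr} shows that $\Gamma^*$ is dense in $\SL_d(\bb K)$. The increasing union $W=\bigcup_k\cl E_\beta^{\Gamma'_k}$ is nonzero. It is stable under $\Gamma^*$, because every conjugate of a group $J_k$ contains another one.

Suppose that $W$ is finite dimensional. The kernel of the action of $\Gamma^*$ on $W$ then contains some $\Gamma'_k$. The closure of this kernel in $\SL_d(\bb K)$ is an infinite normal subgroup, so it is the whole group. The stabilizer of an element of $W$ is closed, since each $f\in S$ has open stabilizer. Hence $W$ is fixed pointwise by $\SL_d(\bb K)$. This group is transitive on $\bb K^d\setminus\{0\}$, so every element of $W$ is a multiple of Haar measure. That forces $\beta=q^{-d}$, whereas $|\beta|=q^{-d/2}$.
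\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{large}]
Let $\Gamma_k$ be the intersection of $\Gamma$ with the image of $\Gamma'_k$ in $\PGL_d(\bb K)$. These groups form an $r$-tower in $\Gamma$, and $A(\Gamma_k)$ maps onto $A(\Gamma'_k)$. The assertion follows from Proposition \ref{eigen} and Lemmas \ref{reduction} and \ref{growth}.
\end{proof}

\section{K-theory}

The second assertion of Theorem \ref{large} follows from the first and the next proposition, since factoring out a cyclic subgroup lowers the $\ell$-rank by at most one.

\begin{proposition}\label{embed}
If $\Gamma$ is a torsion free cocompact lattice in $\PGL_3(\bb K)$, then $A(\Gamma)$ is finite and the kernel of \textup{(\ref{toK})} is contained in the subgroup generated by $[\id]$.
\end{proposition}

\begin{proof}
The group $\Gamma$ has property (T), so $H^1(\Gamma,\bb Z)=H^1(\Gamma,\bb Q)=0$ \cite{bhv}. Let $\mu$ be an invariant rational valued distribution. Its mass is zero, because $[\id]$ has finite order in $A(\Gamma)$. By Lemma \ref{partition}(b), the function $(u,v)\mapsto\mu(\cl P(u,v))$ is a $1$-cocycle on $\Gamma\backslash\Delta$. It therefore equals $g(v)-g(u)$ for some $\Gamma$-invariant function $g$.

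By Lemma \ref{partition}(a), $g(u)$ is the average of $g(v)$ over the directed edges $(u,v)$. Any two vertices are joined by a directed path, so $g$ is constant by the maximum principle. Thus $\mu=0$, and the finitely generated group $A(\Gamma)$ is finite.

Let $\cl P^*$ be the dual projective plane, and put
\[
B=\bigl(C(\cl P,\bb Z)\oplus C(\cl P^*,\bb Z)\bigr)/\bb Z(\id,-\id).
\]
The incidence graph of $\cl P$ is connected, so there is an exact sequence
\[
0\longrightarrow B\longrightarrow C(\Omega,\bb Z)\longrightarrow\St\longrightarrow0,
\]
where $\St$ is the Steinberg module. Borel--Serre duality \cite{bs} gives $H_1(\Gamma,\St)\cong H^1(\Gamma,\bb Z)=0$. Hence $B_\Gamma$ embeds in $C(\Omega,\bb Z)_\Gamma$. By right exactness of coinvariants, the kernel of $A(\Gamma)\to B_\Gamma$ consists of multiples of $[\id]$.

Finally, the action on $\Omega$ is amenable, so by \cite{tu} Kasparov's spectral sequence \cite{kas}
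\[
E^2_{ij}=H_i(\Gamma,K_j(C(\Omega)))
\]
converges to $K_*(\fk A_\Gamma)$. Its terms vanish unless $0\le i\le2$ and $j$ is even. All differentials are therefore zero, and $C(\Omega,\bb Z)_\Gamma$ embeds in $K_0(\fk A_\Gamma)$.
\end{proof}

\section{Drinfeld's space and proof of Theorem \ref{csp}}

Let $\bb H$ be the complement of the $\bb K$-rational hyperplanes in rigid analytic projective $n$-space. Use the projective space of the dual of $\bb K^d$, so that these hyperplanes are parametrized by $\cl P$. If $\Gamma$ is a torsion free cocompact lattice in $\PGL_d(\bb K)$, then $\Gamma\backslash\bb H$ is a smooth, projective, geometrically connected variety over $\bb K$ \cite{mus}. Denote by $Y_\Gamma$ its base change to $\bb C_p$, the completed algebraic closure of $\bb K$. Two published results are needed.

\smallskip
\noindent\textbf{Cohomology} (Schneider and Stuhler \cite[Sections 3--5]{ss}). If the prime $\ell$ does not divide $q$, then $H^1_{\text{\'et}}(\bb H_{\bb C_p},\bb F_\ell(1))$ is $\PGL_d(\bb K)$-equivariantly isomorphic to the space of $\bb F_\ell$-valued distributions on $\cl P$ of mass zero. The absolute Galois group of $\bb K$ acts trivially on it. There is a Galois equivariant spectral sequence
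\[
H^i\bigl(\Gamma,H^j_{\text{\'et}}(\bb H_{\bb C_p},\bb F_\ell(1))\bigr)\Longrightarrow H^{i+j}_{\text{\'et}}(Y_\Gamma,\bb F_\ell(1)).
\]

\noindent\textbf{Uniformization} (Varshavsky \cite[First Main Theorem]{va}; see also \cite[Chapter 6]{rz}). Let $D$ be as in Theorem \ref{csp}. Let $\SU(D')$ be the inner form of $\SU(D)$ which is compact at all real places, split at $\fk p$, and unchanged at the other finite places; for its existence see \cite[Section 2]{cl91}. There are a torsion free lattice $\Gamma$ in $\PGL_d(\bb K)$, commensurable with the image of a $\{\fk p\}$-arithmetic subgroup of $\SU(D')$, and an isomorphism $\bb C_p\cong\bb C$, such that
\begin{equation}\label{uniform}
Y_\Gamma(\bb C)\cong\Lambda\backslash\bb B^n .
\end{equation}
Here $\bb B^n$ is the complex ball and $\Lambda$ is a torsion free lattice in $\PU(n,1)$, commensurable with the image of an arithmetic subgroup of $\SU(D)$.

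\smallskip
The last statement is the uniformization theorem for one geometric component of the Shimura variety, at a level which is maximal at $\fk p$ and sufficiently small elsewhere. Since $D$ ramifies only above $\fk p$, the algebra $D'$ splits at every place and is a matrix algebra. Therefore $\Gamma$ is of hermitian type.

\begin{lemma}\label{kummer}
If the prime $\ell$ does not divide $q(q-1)$, then for every torsion free cocompact lattice $\Gamma$ in $\PGL_d(\bb K)$,
\[
\dim H^1_{\textup{\'et}}(Y_\Gamma,\bb F_\ell)\ \ge\ \dim A(\Gamma)\otimes\bb F_\ell-1 .
\]
\end{lemma}

\begin{proof}
The spectral sequence gives an exact sequence of Galois modules
\[
H^1_{\text{\'et}}(Y_\Gamma,\bb F_\ell(1))\longrightarrow H^1_{\text{\'et}}(\bb H_{\bb C_p},\bb F_\ell(1))^\Gamma\longrightarrow H^2(\Gamma,\bb F_\ell(1)).
\]
An arithmetic Frobenius element acts trivially on the middle term, and acts on the last term as multiplication by $q\not\equiv1\pmod\ell$. The second map is therefore zero, and the first is surjective. The middle term consists of the homomorphisms $A(\Gamma)\to\bb F_\ell$ which vanish on $[\id]$.
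\end{proof}

\begin{lemma}\label{bounded}
Suppose that the congruence kernel $\cl C$ of $\SU(D)$ is finite. Then, for every $r$-tower $(\Lambda_k)$ in $\Lambda$ and every prime $\ell$, the dimension of $\Hom(\Lambda_k,\bb F_\ell)$ is bounded.
\end{lemma}

\begin{proof}
Intersecting the tower with a fixed subgroup of finite index lowers these dimensions by at most a constant. It may therefore be assumed that $\Lambda_0$ is an arithmetic subgroup of $\SU(D)(F)$. Let $\overline\Lambda_k$ be the closure of $\Lambda_k$ in the finite adelic group. The profinite completion of $\Lambda_k$ is an extension of $\overline\Lambda_k$ by a subgroup of $\cl C$. It is thus enough to bound the dimension of the space of continuous homomorphisms $\overline\Lambda_k\to\bb F_\ell$.

By strong approximation, $\overline\Lambda_0$ is compact and open. For a sufficiently large finite set $\Sigma$ of finite places it has the form $Q\times Q'$. Here $Q$ is a compact subgroup of $\prod_{v\in\Sigma}\SU(D)(F_v)$, and $Q'$ is a product of hyperspecial subgroups, each of which is topologically perfect. The quotient $\overline\Lambda_0/\overline\Lambda_k$ is a finite $r$-group, hence solvable, so $\overline\Lambda_k$ contains $Q'$. Every continuous homomorphism $\overline\Lambda_k\to\bb F_\ell$ therefore factors through the closed subgroup $\overline\Lambda_k/Q'$ of $Q$.

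The group $Q$ is a closed subgroup of a finite product of compact analytic groups over $p$-adic fields. It consequently has finite rank \cite{ddms}: there is a uniform bound for the number of topological generators of its closed subgroups. This gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{csp}]
Take $\Gamma$ and $\Lambda$ as in (\ref{uniform}). By Theorem \ref{large}, there are a prime $\ell$ not dividing $q(q-1)$ and an $r$-tower $(\Gamma_k)$ in $\Gamma$ such that $\dim A(\Gamma_k)\otimes\bb F_\ell\to\infty$.

Each $Y_{\Gamma_k}$ is a connected finite \'etale cover of $Y_\Gamma$, and is Galois over $Y_{\Gamma_0}$ with group $\Gamma_0/\Gamma_k$. By (\ref{uniform}), the fundamental groups $\Lambda_k$ of the manifolds $Y_{\Gamma_k}(\bb C)$ form an $r$-tower in $\Lambda$. The comparison theorem for \'etale cohomology and Lemma \ref{kummer} give
\[
\dim\Hom(\Lambda_k,\bb F_\ell)=\dim H^1_{\text{\'et}}(Y_{\Gamma_k},\bb F_\ell)\ \ge\ \dim A(\Gamma_k)\otimes\bb F_\ell-1\longrightarrow\infty .
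\]
By Lemma \ref{bounded}, the congruence kernel cannot be finite.
\end{proof}

\end{document}
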